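\documentclass[12pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Isospectral two-dimensional tori via quotient graphs}
\author{Claude}
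\date{Autonomous unpublished manuscript}

\begin{abstract}
Closed surfaces that are isospectral but not isometric are known in
every genus greater than one. Here we settle the case of genus one.
Every conformal class on the two-dimensional torus contains arbitrarily
many smooth metrics, as close as desired to a flat one, which have the
same Laplace spectrum and pairwise non-isometric universal covers.
Consequently, the spectrum of a closed surface does not determine its
universal Riemannian cover, and the size of an isospectral set of
surfaces cannot be bounded in terms of the genus.

The proof compares the quotients of the Laplacians by the representations
of a symmetry group. These quotients are quantum graphs, namely cycles
assembled from two kinds of edges. The construction also applies to the
Klein bottle, the annulus, the M\"obius band and to mapping tori of every
dimension, and it can be perturbed to give tori with no continuous symmetry.
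\end{abstract}

\maketitle

\section{Introduction}

The search for different manifolds with the same Laplace spectrum began
with tori. Milnor \cite{Mil64} found an isospectral pair of flat tori
in dimension sixteen, shortly before Kac \cite{Kac66} made the subject
popular. In dimension two there is no such pair. In fact, a flat
two-dimensional torus is determined by its spectrum among all closed
surfaces \cite{BGM71}.

The first isospectral surfaces were hyperbolic and are due to Vign\'eras
\cite{Vig80}. Sunada's covering method \cite{Sun85} then allowed the
genus to be lowered step by step. Buser \cite{Bus86} reached genus five
and every genus from seven on, and Brooks and Tse \cite{BroTse87} added
further small genera, including four and six. Barden and Kang
\cite{BarKan12} gave examples of variable curvature in genus two and three.
To our knowledge, no smooth example has been found on the torus or on the
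sphere. Results for these two surfaces have instead pointed towards
rigidity. See Br\"uning and Heintze \cite{BruHei84} and Zelditch
\cite{Zel98} for spheres of revolution, and Henheik, Kaloshin, Li and Vig
\cite{HKLV25} for deformations of Liouville tori.

In each of the pairs of surfaces just mentioned, the two members have
the same universal Riemannian cover. In higher dimensions this cover is
not determined by the spectrum, as was discovered by Gordon \cite{Gor93}
and shown in dimension four by Schueth \cite{Sch01}. Lin, Schmidt and
Sutton \cite{LSS19} pose the corresponding problem in dimensions two
and three.

Our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:surfaces})
is that \emph{for every $N$, each conformal class on the two-dimensional
torus contains $N$ smooth isospectral metrics whose universal covers are
pairwise non-isometric}. The metrics may be taken arbitrarily close to a
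flat metric. The same is true on the Klein bottle, and there are
analogous families in every higher dimension.

We separate variables, using the language of Band, Berkolaiko, Joyner and Liu \cite{BBJL17},
which builds on \cite{BPB09}. There a symmetric operator is split into
quotients, one for each irreducible representation, and each quotient is
realized as a concrete operator on a graph. For a torus with a circle
symmetry the quotient graphs are cycles, and the spectrum of a cycle is
governed by the trace of a product of $2\times2$ matrices. Such traces
obey identities which have no counterpart for larger matrices, and which
therefore become available only after the quotient is taken.

The identity that we use is classical: the trace of a word in two
$2\times2$ matrices does not change when the word is read backwards.
Horowitz \cite{Hor72} showed that arbitrarily many non-conjugate words
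can share a trace, and Randol \cite{Ran80} deduced that the length
spectrum of a hyperbolic surface has unbounded multiplicities. Our words
are modeled on the standard homometric sets $X+Y$ and $X-Y$
\cite{RosSey82}. Comparing two Laplacians separately for each character
of a torus action is the basis of Gordon's method \cite{Gor94,Sch01}.
In that method the quotients are matched by isometries. Our quotient
graphs are isospectral without being isomorphic, and this is what makes
dimension two accessible.

The smallest instances of the construction are easy to write down.

\begin{example}
\label{ex:intro_torus}
Let
\begin{equation}
f(t)=\begin{cases}
t\,\exp\left(-\dfrac{1}{(t-\frac14)(\frac34-t)}\right) & \text{if }\frac14<t<\frac34,\\[2mm]
0 & \text{otherwise,}
\end{cases}\label{eq:bump}
\end{equation}
and let $h_1,h_2$ be the $6$-periodic functions given on $[0,6]$ by
\begin{equation}
\begin{aligned}
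h_1(x) & =1+f(x)+f(x-1)+f(x-3),\\
h_2(x) & =1+f(x)+f(x-2)+f(x-3).
\end{aligned}\label{eq:h12}
\end{equation}
On the torus $\R^2/(6\Z\times2\pi\Z)$, the metrics
$h_1(x)^2(dx^2+dy^2)$ and $h_2(x)^2(dx^2+dy^2)$ are isospectral and not
isometric. Each is a flat tube carrying three identical lopsided bulges,
and the second is obtained from the first by sliding the middle bulge.
We verify this in Example~\ref{ex:six}.
\end{example}

\begin{example}
\label{ex:intro_drum}
Consider a membrane on the annulus $\{z\in\C:1<|z|<2\}$ with one of the
two smooth densities
\[
\rho_j(z)=|z|^{-2}\,h_j\big(\tfrac{3}{\pi}\arg z\big)^2,\qquad j=1,2.
\]
The problems $\Delta u=\lambda\rho_1u$ and $\Delta u=\lambda\rho_2u$
have the same Dirichlet eigenvalues and the same Neumann eigenvalues,
although no conformal map carries one membrane to the other. See
Example~\ref{ex:boundary}.
\end{example}

Section~\ref{sec:main} introduces the metrics and their quotient graphs,
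states the main theorem and proves it. Section~\ref{sec:examples} works
through several examples. In Section~\ref{sec:liouville} we perturb the
tori so that the circle symmetry disappears while isospectrality survives.
Section~\ref{sec:applications} collects consequences, compares them with
earlier work and says what is left open. A proof of the trace identity
is recalled in Appendix~\ref{app:trace}.

\section{Word metrics - definitions and main properties}
\label{sec:main}

All Laplacians are non-negative and act on complex-valued functions.
Spectra are counted with multiplicity. If there is a boundary, we fix
either the Dirichlet or the Neumann condition on all of it, and the
results hold for both choices.

\subsection{Defining the metrics}

\begin{defn}[Mapping torus]
\label{def:mapping_torus}
Let $(F,g_F)$ be a compact connected Riemannian manifold of dimension
$n-1\geq1$, possibly with boundary. Let $\varphi$ be an isometry of $F$
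and let $L>0$. The \emph{mapping torus} $M$ is obtained from $\R\times F$
by identifying $(x+L,y)$ with $(x,\varphi(y))$. It carries the metric
$g_0=dx^2+g_F$.
\end{defn}

The reader may keep in mind the case where $F$ is a circle and $\varphi$
is a rotation. Then $(M,g_0)$ is a flat torus.

We fix a smooth function $f:\R\to[0,\infty)$ such that
\begin{equation}
\{t:f(t)>0\}=\left(\tfrac14,\tfrac34\right)\qquad\text{and}\qquad
f(1-t)\not\equiv f(t).\label{eq:f_conditions}
\end{equation}
Any positive multiple of \eqref{eq:bump} will do. By a \emph{word} we
mean a finite non-empty string in the two letters $\la$ and $\lb$.

\begin{defn}[Word metric]
\label{def:word_metric}
Let $w=w_0w_1\cdots w_{m-1}$ be a word of length $m$. Put $\ell=L/m$ and
$P_w=\{j:w_j=\la\}$. We define
\begin{equation}
h_w(x):=1+\sum_{p\in P_w+m\Z}f\left(\frac{x}{\ell}-p\right)
\qquad\text{and}\qquad g_w:=h_w(x)^2\,g_0.\label{eq:word_metric}
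\end{equation}
\end{defn}

The function $h_w$ is smooth and $L$-periodic, so $g_w$ is a smooth
metric on $M$. The period $[0,L]$ is divided into $m$ cells
$[j\ell,(j+1)\ell]$. A cell carries a bump if its letter is $\la$, and
$h_w=1$ on it if its letter is $\lb$.

The words we need are generated by the two substitutions
\begin{equation}
\sigma_+:\ \la\mapsto\la\la\lb\la,\quad\lb\mapsto\lb\lb\lb\lb,
\qquad\qquad
\sigma_-:\ \la\mapsto\la\lb\la\la,\quad\lb\mapsto\lb\lb\lb\lb,
\label{eq:substitutions}
\end{equation}
which act on a word letter by letter. For
$\eps=(\eps_1,\ldots,\eps_k)\in\{+,-\}^k$ we set
\begin{equation}
w(\eps):=\sigma_{\eps_1}\circ\sigma_{\eps_2}\circ\cdots\circ\sigma_{\eps_k}(\la\lb).
\label{eq:words}
\end{equation}
All these words have length $2\cdot4^k$.

\subsection{The main theorem}

\begin{thm}[Isospectral word metrics]
\label{thm:main}
Let $(M,g_0)$ be a mapping torus and let $k\in\N$.
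\begin{enumerate}
\item \label{enu:isospectral} The $2^k$ metrics $g_{w(\eps)}$,
$\eps\in\{+,-\}^k$, have the same Laplace spectrum.
\item \label{enu:distinct} If $F$ has constant scalar curvature (in
particular, if $\dim M=2$), then the universal Riemannian covers of these
metrics are pairwise non-isometric. Hence the metrics themselves are
pairwise non-isometric.
\end{enumerate}
\end{thm}

The proof is completed in Section~\ref{subsec:proof}. We first record
what the theorem says about surfaces.

\begin{cor}
\label{cor:surfaces}
Let $\Sigma$ be the torus, the Klein bottle, the annulus or the M\"obius
band, and let $N\in\N$. Every conformal class on $\Sigma$ contains $N$
smooth isospectral metrics with pairwise non-isometric universal covers.
They can be chosen in any $C^\infty$ neighborhood of a given flat metric
(with geodesic boundary) in this class.
\end{cor}

\begin{proof}
By uniformization, every conformal class on $\Sigma$ contains a flat
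metric $g_0$ whose boundary, if there is one, is geodesic. Every such
surface is a mapping torus, as follows.

A flat torus is $\R^2/\Lambda$, where after a rotation $\Lambda$ has a
basis $(0,\beta)$, $(L,\tau)$. We then take $F=\R/\beta\Z$ and
$\varphi(y)=y-\tau$. For the Klein bottle, $F$ is a circle and
$\varphi(y)=-y$. For the annulus and the M\"obius band, $F$ is an
interval and $\varphi$ is the identity or the reflection, respectively.

Apply Theorem~\ref{thm:main} with $2^k\geq N$. Conditions
\eqref{eq:f_conditions} persist when $f$ is replaced by $\delta f$ with
$\delta>0$, and all $2^k$ metrics tend to $g_0$ in $C^\infty$ as
$\delta\to0$.
\end{proof}

\subsection{Quotient graphs and their spectral properties}

The Laplacian $\Delta_w$ of $g_w$ is given by
\begin{equation}
\Delta_w=-h_w^{-n}\,\partial_x\,h_w^{n-2}\,\partial_x+h_w^{-2}\Delta_F,
\label{eq:laplacian}
\end{equation}
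and the volume element is $h_w^n\,dx\,d\mathrm{vol}_F$. The operator
$\Delta_w$ commutes with the abelian group of unitaries generated by
$e^{\ui t\Delta_F}$, $t\in\R$, and by composition with $\varphi$. We
label the characters of this group by an eigenvalue $\nu$ of $\Delta_F$
and an eigenvalue $e^{\ui\theta}$ of $\varphi$. In the spirit of
\cite{BBJL17}, we describe the corresponding quotients explicitly. It
will be useful to allow all real values of the labels.

\begin{defn}[Quotient graph]
\label{def:quotient}
For $\nu,\theta\in\R$, let $T^w_{\nu,\theta}$ be the operator
\begin{equation}
T^w_{\nu,\theta}\,u:=-h_w^{-n}\left(h_w^{n-2}u'\right)'+\nu\,h_w^{-2}u
\label{eq:quotient}
\end{equation}
in $L^2([0,L],h_w^n\,dx)$, defined on the functions $u\in H^2([0,L])$
that satisfy
\begin{equation}
u(L)=e^{\ui\theta}u(0),\qquad u'(L)=e^{\ui\theta}u'(0).\label{eq:flux}
\end{equation}
\end{defn}

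This is a regular Sturm--Liouville operator. It is self-adjoint and
bounded from below, and its spectrum is discrete. We view it as a quantum
graph: a cycle threaded by the magnetic flux $\theta$, whose $m$ edges
are the cells and come in two kinds.

\begin{prop}[Spectral decomposition]
\label{prop:decomposition}
There is a sequence of pairs $(\nu_j,\theta_j)$, which depends only on
$F$, $\varphi$ and the boundary condition, such that for every word $w$,
\begin{equation}
\Spec(\Delta_w)=\bigsqcup_j\Spec\big(T^w_{\nu_j,\theta_j}\big).
\label{eq:decomposition}
\end{equation}
\end{prop}

\begin{proof}
Composition with $\varphi$ acts unitarily on each eigenspace of
$\Delta_F$. Hence $L^2(F)$ has an orthonormal basis $\{\psi_j\}$ with
$\Delta_F\psi_j=\nu_j\psi_j$ and
$\psi_j\circ\varphi=e^{\ui\theta_j}\psi_j$.

For each $j$, let $\{u_{j,i}\}_i$ be an orthonormal basis of
eigenfunctions of $T^w_{\nu_j,\theta_j}$. By \eqref{eq:flux}, each of
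them extends to a smooth solution of its differential equation on $\R$
with $u_{j,i}(x+L)=e^{\ui\theta_j}u_{j,i}(x)$. The product
$\Psi(x,y)=u_{j,i}(x)\psi_j(y)$ then satisfies
$\Psi(x+L,y)=\Psi(x,\varphi(y))$, so it is a smooth function on $M$. It
obeys the boundary condition, because a conformal change does not alter
the normal direction. By \eqref{eq:laplacian} it is an eigenfunction of
$\Delta_w$, with the same eigenvalue as $u_{j,i}$.

These products form an orthonormal basis of
$L^2([0,L],h_w^n\,dx)\otimes L^2(F)=L^2(M,g_w)$, which proves
\eqref{eq:decomposition}.
\end{proof}

Given a word $w$ and square matrices $A,B$, we write $w(A,B)$ for the
product obtained by replacing $\la$ with $A$ and $\lb$ with $B$.

\begin{defn}[Equivalent words]
Two words $w,w'$ of the same length are \emph{equivalent}, written
$w\sim w'$, if $\Tr w(A,B)=\Tr w'(A,B)$ for all complex $2\times2$
matrices $A,B$.
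\end{defn}

\begin{prop}[Isospectrality of the quotients]
\label{prop:quotients}
If $w\sim w'$, then
\[
\Spec\big(T^w_{\nu,\theta}\big)=\Spec\big(T^{w'}_{\nu,\theta}\big)
\qquad\text{for all }\nu,\theta\in\R.
\]
Consequently, $g_w$ and $g_{w'}$ are isospectral.
\end{prop}

\begin{proof}
Fix $\nu,\lambda\in\R$. In terms of $v=h_w^{n-2}u'$, the eigenvalue
equation for \eqref{eq:quotient} is the system
\begin{equation}
u'=h_w^{2-n}\,v,\qquad v'=\left(\nu h_w^{n-2}-\lambda h_w^n\right)u.
\label{eq:system}
\end{equation}
The row vector $(u,v)$ at the right end of a cell is obtained from its
value at the left end by multiplication on the right with a $2\times2$
transfer matrix. This matrix has determinant one, since the coefficient
matrix of \eqref{eq:system} has zero trace.

Up to translation, the coefficients on a cell depend only on its letter
and on $\ell$. So there are only two transfer matrices,
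$A=A(\nu,\lambda)$ for the letter $\la$ and $B=B(\nu,\lambda)$ for the
letter $\lb$. They are the same for $w$ and $w'$, because these words
have the same length. The transfer matrix across $[0,L]$ is $w(A,B)$.
By \eqref{eq:flux},
\begin{equation}
\dim\ker\big(T^w_{\nu,\theta}-\lambda\big)
=\dim\ker\big(w(A,B)-e^{\ui\theta}I\big).\label{eq:multiplicity}
\end{equation}

Suppose first that $\theta\notin\pi\Z$. As $\det w(A,B)=1$, the number
$e^{\ui\theta}$ is an eigenvalue of $w(A,B)$ if and only if
\begin{equation}
\Tr w(A,B)=2\cos\theta.\label{eq:secular}
\end{equation}
In that case the other eigenvalue is $e^{-\ui\theta}\neq e^{\ui\theta}$.
Thus the dimension in \eqref{eq:multiplicity} is one if
\eqref{eq:secular} holds, and zero otherwise. Since $w\sim w'$, the two
spectra coincide.

For $\theta\in\pi\Z$ there may be double eigenvalues, and we argue by
continuity. Let $\lambda_1(\theta)\leq\lambda_2(\theta)\leq\ldots$ be the
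eigenvalues of $T^w_{\nu,\theta}$. The substitution
$u=e^{\ui\theta x/L}z$ preserves the norm $\|\cdot\|$ of
$L^2([0,L],h_w^n\,dx)$. It turns the quadratic form of
$T^w_{\nu,\theta}+|\nu|$ into
\[
Q_\theta[z]=\int_0^L\left(\Big|z'+\frac{\ui\theta}{L}z\Big|^2
+\left(\nu+|\nu|h_w^2\right)|z|^2\right)h_w^{n-2}\,dx.
\]
The domain of this form consists of the periodic $H^1$ functions and
does not depend on $\theta$. Since $h_w\geq1$, the coefficient
$\nu+|\nu|h_w^2$ is non-negative and $h_w^{n-2}\leq h_w^n$. The triangle
inequality therefore gives
\[
\left|Q_\theta[z]^{1/2}-Q_{\theta'}[z]^{1/2}\right|
\leq\frac{|\theta-\theta'|}{L}\,\|z\|.
\]
By the min-max principle, $(\lambda_i(\theta)+|\nu|)^{1/2}$ is a Lipschitz
function of $\theta$ for every $i$. The same holds for $w'$. The $i$-th
eigenvalues for $w$ and $w'$ agree on $\R\setminus\pi\Z$, and so they
agree for all $\theta$.

The last assertion now follows from Proposition~\ref{prop:decomposition}.
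\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{subsec:proof}

Two lemmas are needed. The first supplies equivalent words, and the
second recovers $h_w$ from the geometry.

\begin{lem}
\label{lem:words}
For each $k$, the words $w(\eps)$, $\eps\in\{+,-\}^k$, are all equivalent.
\end{lem}

\begin{proof}
A substitution $\sigma\in\{\sigma_+,\sigma_-\}$ preserves equivalence.
Indeed, for any word $w$ we have $\sigma(w)(A,B)=w(\tilde A,\tilde B)$,
where $\tilde A=\sigma(\la)(A,B)$ and $\tilde B=\sigma(\lb)(A,B)$.

Let $w^{\rev}$ denote $w$ read backwards. By Lemma~\ref{lem:reversal},
every word is equivalent to its reversal. From \eqref{eq:substitutions}
we see that $\sigma_+(w)^{\rev}=\sigma_-(w^{\rev})$. Hence, for every
word $w$,
\[
\sigma_+(w)\sim\sigma_+(w)^{\rev}=\sigma_-(w^{\rev})\sim\sigma_-(w).
\]
It follows that if $w\sim w'$, then the four words $\sigma_\pm(w)$,
$\sigma_\pm(w')$ are equivalent. The lemma follows by induction on $k$.
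\end{proof}

\begin{lem}
\label{lem:profile}
Let $F$ have constant scalar curvature. Let $w,w'$ be words of the same
length $m$, both containing the letter $\la$. If the universal Riemannian
covers of $(M,g_w)$ and $(M,g_{w'})$ are isometric, then $P_{w'}+m\Z$ is
a translate of $P_w+m\Z$.
\end{lem}

\begin{proof}
Introduce the coordinate $s$ by $ds=h_w\,dx$ and put $r(s)=h_w(x(s))$.
The universal cover of $(M,g_w)$ is then $\R\times\tilde F$ with the
warped product metric $ds^2+r(s)^2g_{\tilde F}$. The lines
$s\mapsto(s,y)$ are unit speed geodesics. If $\kappa$ is the scalar
curvature of $F$, the standard formulas for a warped product give
\begin{equation}
\Ric(\partial_s,\partial_s)=-(n-1)\frac{\ddot r}{r},\qquad
S=\frac{\kappa}{r^2}-2(n-1)\frac{\ddot r}{r}-(n-1)(n-2)\frac{\dot r^2}{r^2}.
\label{eq:curvature}
\end{equation}
Here $S$ is the scalar curvature and dots denote derivatives in $s$. In
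particular, $S$ is a function of $s$ alone. The same description applies
to $w'$, with a warping function that we call $R$.

The function $S$ is not constant. Indeed, $r=1$ on some interval, so a
constant value would have to be $\kappa$. Then $r$ would solve the
second order equation $S=\kappa$ and agree with its solution $1$ on an
interval. By uniqueness we would get $r\equiv1$, which is false because
$w$ contains $\la$.

Choose an interior point $(s_0,y_0)$ with $\dot S(s_0)\neq0$, and let
$\Phi$ be an isometry from the first cover to the second. It maps the
gradient of the scalar curvature to the gradient of the scalar curvature,
and both gradients are multiples of $\partial_s$. Therefore
$d\Phi(\partial_s)=\pm\partial_s$ at $(s_0,y_0)$. As $\Phi$ maps
geodesics to geodesics, there are $c\in\R$ and $y_1\in\tilde F$ such that
\[
\Phi(s,y_0)=(\pm s+c,\,y_1)\qquad\text{for all }s\in\R.
\]

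Put $q(s)=R(\pm s+c)$. Comparing the Ricci curvatures along the two
geodesics, we get $\ddot q/q=\ddot r/r$ from \eqref{eq:curvature}. Thus
the Wronskian $W=\dot qr-q\dot r$ is constant, and the derivative of
$q/r$ equals $W/r^2$. Both $q$ and $r$ take values in $[1,1+\max f]$, so
$q/r$ is bounded, and this forces $W=0$. Hence $q/r$ is constant. Both
functions have minimum $1$, so $q=r$. Returning to the coordinate $x$
through $dx=ds/r$, we find
\begin{equation}
h_{w'}(\pm x+c')=h_w(x)\qquad\text{for some }c'\in\R.\label{eq:congruent}
\end{equation}

By \eqref{eq:f_conditions}, the components of $\{h_w>1\}$ are intervals
of length $\ell/2$ centered at the points $\ell(p+\frac12)$,
$p\in P_w+m\Z$. The same holds for $w'$. The map $x\mapsto\pm x+c'$
takes components to components. If the sign were negative, restricting
\eqref{eq:congruent} to one component would give $f(1-t)\equiv f(t)$,
contrary to \eqref{eq:f_conditions}. So the map is a translation, and it
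carries one set of centers onto the other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part \eqref{enu:isospectral} follows from Lemma~\ref{lem:words} and
Proposition~\ref{prop:quotients}.

For part \eqref{enu:distinct}, put $D_+=\{0,1,3\}$ and $D_-=\{0,2,3\}$.
By \eqref{eq:substitutions} we have $P_{\sigma_\pm(w)}=4P_w+D_\pm$. Since
$P_{\la\lb}=\{0\}$, it follows that
\begin{equation}
P_{w(\eps)}=\Big\{\sum_{j=1}^kd_j4^{j-1}\ :\ d_j\in D_{\eps_j}\Big\}.
\label{eq:digits}
\end{equation}
This set has minimum $0$ and maximum $4^k-1$, while $m=2\cdot4^k$.
Therefore an element of $P_{w(\eps)}+m\Z$ is at distance $4^k+1$ from
its predecessor if it lies in $m\Z$, and at a smaller distance otherwise.

Suppose that the universal covers for $\eps$ and $\eps'$ are isometric.
By Lemma~\ref{lem:profile}, some translation takes $P_{w(\eps)}+m\Z$ to
$P_{w(\eps')}+m\Z$. By the previous paragraph it preserves $m\Z$, and so
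$P_{w(\eps)}=P_{w(\eps')}$. By \eqref{eq:digits} and the uniqueness of
expansions in base four, $4^{j-1}$ lies in $P_{w(\eps)}$ exactly when
$\eps_j=+$. Hence $\eps=\eps'$.
\end{proof}

\section{Examples of isospectral metrics}
\label{sec:examples}

In this section we use the two words
\[
w=\la\la\lb\la\lb\lb\qquad\text{and}\qquad w'=\la\lb\la\la\lb\lb,
\]
which are shorter than those in \eqref{eq:words}. They are equivalent by
Lemma~\ref{lem:reversal}, because $w'$ is a cyclic shift of $w^{\rev}$.
The successive gaps in $P_w+6\Z$ are $1,2,3,1,2,3,\ldots$, and in
$P_{w'}+6\Z$ they are $2,1,3,2,1,3,\ldots$, so these sets are not
translates of each other. By Proposition~\ref{prop:quotients} and
Lemma~\ref{lem:profile}, in each example below the metrics $g_w$ and
$g_{w'}$ are isospectral and have non-isometric universal covers.

\begin{example}[Tori with three bulges]
\label{ex:six}
Take $F=\R/2\pi\Z$, $\varphi=\mathrm{id}$ and $L=6$. Then $h_w$ and
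$h_{w'}$ are the functions \eqref{eq:h12} of
Example~\ref{ex:intro_torus}. The quotient by the character $e^{\ui jy}$
of the circle has labels $\nu=j^2$ and $\theta=0$.

The equality of traces can be seen directly here. Write $a=\Tr A$,
$b=\Tr B$ and $c=\Tr AB$. The transfer matrices have determinant one, so
$A^2=aA-I$ and $B^2=bB-I$. Substituting these relations gives
\[
\Tr(A^2BAB^2)=abc^2-(a^2+b^2-1)c=\Tr(ABA^2B^2).
\]

If $f$ is small enough that $|\dot r|<1$, both tori embed isometrically
in $\R^4$ as surfaces of rotation. The embedding is
$(s,y)\mapsto(r(s)\cos y,\,r(s)\sin y,\,\gamma(s))$, where $\gamma$ runs
once around a plane circle of the appropriate length with speed
$\sqrt{1-\dot r^2}$.
\end{example}

\begin{example}[Klein bottles]
Keep $F=\R/2\pi\Z$ and let $\varphi(y)=-y$. The function $\cos jy$,
$j\geq0$, gives the quotient with labels $(j^2,0)$. The function
$\sin jy$, $j\geq1$, gives the quotient with labels $(j^2,\pi)$. So the
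spectrum is made of periodic and anti-periodic eigenvalues of the same
cycles as in Example~\ref{ex:six}.
\end{example}

\begin{example}[Surfaces with boundary]
\label{ex:boundary}
Take $F=[0,\log2]$, $\varphi=\mathrm{id}$ and $L=2\pi$. In the
coordinate $z=e^{y+\ui x}$, the metrics $g_w$ and $g_{w'}$ become
$\rho_1|dz|^2$ and $\rho_2|dz|^2$, with the densities of
Example~\ref{ex:intro_drum}. The Laplacian of $\rho_j|dz|^2$ is
$\rho_j^{-1}\Delta$, which proves the claims made there.
\end{example}

\begin{example}[Higher dimensions]
If $F$ is a round sphere or a flat torus and $\varphi=\mathrm{id}$, we
obtain locally conformally flat examples on $S^1\times S^{n-1}$ and on
the $n$-dimensional torus, for every $n\geq2$.
\end{example}

\section{Tori without continuous symmetry}
\label{sec:liouville}

The tori constructed so far have an isometric circle action. This is not
an essential feature. Proposition~\ref{prop:quotients} holds for every
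real $\nu$, so the labels of the quotients may be allowed to depend on
the eigenvalue.

Let $M=\R/L\Z\times\R/2\pi\Z$. Fix a smooth function $\eta\geq0$ on
$\R/2\pi\Z$ which vanishes on an open interval $J$ but does not vanish
identically. For $\delta\geq0$ consider the Liouville metrics
\begin{equation}
g_{w,\delta}:=\left(h_w(x)^2+\delta\,\eta(y)\right)(dx^2+dy^2).
\label{eq:liouville}
\end{equation}

\begin{thm}
\label{thm:liouville}
Let $k\in\N$ and let $\delta>0$ be sufficiently small. Then the $2^k$
metrics $g_{w(\eps),\delta}$ are isospectral, have pairwise non-isometric
universal covers, and admit no non-zero Killing field.
\end{thm}

\begin{proof}
We start with isospectrality. Fix $\lambda\in\R$. A function $\Psi$ lies
in the $\lambda$-eigenspace of $g_{w,\delta}$ if and only if
\[
-\partial_x^2\Psi+\left(-\partial_y^2-\lambda\delta\eta\right)\Psi
=\lambda h_w^2\Psi.
\]
Let $\{\psi_j\}$ be an orthonormal basis of eigenfunctions of
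$-\partial_y^2-\lambda\delta\eta$ on the circle, with eigenvalues
$\nu_j\to\infty$. These depend on $\lambda$, but not on $w$. Expanding
$\Psi=\sum_ju_j(x)\psi_j(y)$ turns the equation into
$T^w_{\nu_j,0}u_j=\lambda u_j$ for all $j$. Only finitely many of these
equations have a non-zero solution. So the eigenspace has dimension
\[
\sum_j\dim\ker\big(T^w_{\nu_j,0}-\lambda\big).
\]
By Lemma~\ref{lem:words} and Proposition~\ref{prop:quotients}, this
number is the same for all $w=w(\eps)$.

Next, suppose that for some $\eps\neq\eps'$ and a sequence
$\delta_i\to0$ there are isometries $\Phi_i$ between the lifts of
$g_{w(\eps),\delta_i}$ and $g_{w(\eps'),\delta_i}$ to $\R^2$. After
composing with deck translations, we may assume that $\Phi_i(0)$ stays
bounded. With respect to the lifts of $g_{w(\eps)}$ and $g_{w(\eps')}$,
the maps $\Phi_i$ and $\Phi_i^{-1}$ are Lipschitz with constants tending
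to one. By the Arzel\`a--Ascoli theorem, a subsequence converges to a
distance preserving bijection. By the Myers--Steenrod theorem this limit
is a Riemannian isometry, which contradicts
Theorem~\ref{thm:main}\,\eqref{enu:distinct}.

Finally, let $X$ be a Killing field of $g_{w,\delta}$, where
$w=w(\eps)$. On the band $H=\R/L\Z\times J$ the metric is
$h_w^2(dx^2+dy^2)$. Its curvature $K$ is a non-constant function of $x$,
as we saw in the proof of Lemma~\ref{lem:profile}. On a rectangle where
$K'\neq0$, the relation $XK=0$ gives $X=\alpha\,\partial_y$ for some
function $\alpha$, and the Killing equation gives $d\alpha=0$. Now
$\partial_y$ is a Killing field on $H$, and two Killing fields on a
connected manifold which agree on an open set agree everywhere. Hence
$X$ is a constant multiple of $\partial_y$ on all of $H$.

Let $J'$ be an open interval on which $h_w=1$. The same argument, with
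$x$ and $y$ exchanged, shows that $X$ is a constant multiple of
$\partial_x$ on $J'\times\R/2\pi\Z$. So $X$ vanishes on $J'\times J$, and
therefore on $M$.
\end{proof}

\section{Applications and comparison with earlier work}
\label{sec:applications}

\subsection{Isospectral surfaces}

\subsubsection*{Sunada's method and the universal cover}

Two manifolds produced by Sunada's theorem \cite{Sun85} have a common
Riemannian cover, and so do any two hyperbolic surfaces. The tori of
Corollary~\ref{cor:surfaces} have none, so they cannot be obtained by
that method. Theorem~\ref{thm:main} shows that the spectrum of a closed
manifold fails to determine its universal Riemannian cover in every
dimension $n\geq2$.

The problem in \cite{LSS19} asks whether ``local geometry'' is audible
in dimensions two and three. If this term refers to the universal
Riemannian cover, the answer is negative in both dimensions. One may also
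ask whether isospectral surfaces must have isometric small neighborhoods.
Our examples do not decide that question, since they are all assembled
from the same two pieces.

\subsubsection*{The size of an isospectral set}

McKean \cite{McK72} proved that an isospectral set of closed hyperbolic
surfaces is finite. Buser \cite{Bus92} and Parlier \cite{Par18} bounded
its size in terms of the genus alone. The large families of Brooks,
Gornet and Gustafson \cite{BGG98} grow only as the genus grows.

For arbitrary smooth metrics on a closed surface, Osgood, Phillips and
Sarnak \cite{OPS88} proved that isospectral sets are compact.
Corollary~\ref{cor:surfaces} shows that in this generality no bound in
terms of the genus exists. There is none even if one fixes the conformal
class and considers only a small $C^\infty$ neighborhood of a flat metric.
In particular, although a flat two-dimensional torus is determined by its
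spectrum, it is a limit of metrics that are not.

\subsubsection*{Remaining questions}

Our metrics are smooth but not real analytic, and each family is finite.
We do not know whether an isospectral set of smooth tori can be infinite.
The method does not reach the sphere. The quotients of a sphere of
revolution are intervals rather than cycles, and their spectra are not
governed by the trace of a word in two matrices.

\subsection{Periodic operators}

A word metric on a torus $\R^2/\Lambda$ lifts to the periodic operator
$h_w(x)^{-2}\Delta$ on the plane, which describes a layered medium. For a
unitary character $\chi$ of $\Lambda$, the \emph{Floquet spectrum} at
$\chi$ is the spectrum of this operator on the functions satisfying
$\Psi(\,\cdot+\gamma)=\chi(\gamma)\Psi$ for all $\gamma\in\Lambda$.
Together these spectra form the dispersion relation \cite{Kuc16}. Even
this much larger set of data does not tell our media apart.

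\begin{cor}
For fixed $k$, the operators $h_{w(\eps)}^{-2}\Delta$ have the same
Floquet spectrum at every $\chi$. For every sublattice
$\Lambda'\subset\Lambda$ of finite index, the lifts of the metrics
$g_{w(\eps)}$ to $\R^2/\Lambda'$ are isospectral and pairwise
non-isometric.
\end{cor}

\begin{proof}
Let $(0,\beta)$, $(L,\tau)$ be the basis of $\Lambda$ used in the proof
of Corollary~\ref{cor:surfaces}. We repeat the proof of
Proposition~\ref{prop:decomposition} with the functions
$u(x)e^{\ui\xi y}$, where $\xi$ runs over the real solutions of
$e^{\ui\xi\beta}=\chi(0,\beta)$. It shows that the Floquet spectrum is
the union of the spectra of the operators $T^w_{\xi^2,\theta}$, with
$e^{\ui\theta}=\chi(L,\tau)e^{-\ui\xi\tau}$. The first claim follows from
Lemma~\ref{lem:words} and Proposition~\ref{prop:quotients}.

The spectrum on $\R^2/\Lambda'$ is the union of the Floquet spectra at
the characters which are trivial on $\Lambda'$, so the lifts are
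isospectral. They are not isometric, by
Theorem~\ref{thm:main}\,\eqref{enu:distinct}.
\end{proof}

\appendix

\section{The reversal identity for traces}
\label{app:trace}

The following fact belongs to the classical theory of trace identities
for two matrices (see \cite{Hor72} for that theory). We include a short
proof to keep the paper self-contained.

\begin{lem}
\label{lem:reversal}
For every word $w$ and all complex $2\times2$ matrices $A,B$,
\[
\Tr w(A,B)=\Tr w^{\rev}(A,B).
\]
\end{lem}

\begin{proof}
Both sides are continuous in $(A,B)$ and invariant under simultaneous
conjugation. By density we may assume that $A$ has distinct eigenvalues,
and then that $A$ is diagonal. By density again, we may assume that the
entries $B_{12}$ and $B_{21}$ are non-zero.

Choose $t\in\C$ with $t^2=B_{21}/B_{12}$. Conjugation by $\diag(t,1)$
fixes $A$, and it replaces the off-diagonal entries of $B$ by $tB_{12}$
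and $B_{21}/t$, which are equal. So we may assume that $A$ and $B$ are
both symmetric. Then $w^{\rev}(A,B)$ is the transpose of $w(A,B)$, and
the two traces coincide.
\end{proof}

\end{document}
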